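# Fast chaotic perturbations of conservative systems

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study slow-fast systems whose averaged motion preserves a smooth volume on a closed manifold. The fast motion is either a deterministic hyperbolic flow or a diffusion coupled to the slow variable. Under a controllability condition on the effective noise, we prove that the law of the slow variable stays within $\varepsilon^{1/2-\delta}$ of the law of an explicit small-noise diffusion, uniformly over all times. The dimension is arbitrary, and the averaged flow may have separatrices, resonances or chaotic regions. We deduce an averaging principle on the time scale $1/\varepsilon$ for every such flow. In particular, the Freidlin–Wentzell diffusion on the Reeb graph, with its gluing conditions, arises as the limit of a system that contains no noise.

## 1. Introduction

Let $M$ be a closed manifold, and let $X_t$ solve

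$$\dot X_t=b(X_t,\xi_t^\varepsilon),\qquad X_0=x\in M,\tag{1.1}$$

where $\xi^\varepsilon$ evolves $1/\varepsilon$ times faster than $X$. Our main example is $\xi^\varepsilon_t=\xi_{t/\varepsilon}$ with $\xi$ an Anosov flow. In that case only the initial position of $\xi$ is random.

On bounded time intervals, $X$ follows the flow of the averaged field $\bar b$, with Gaussian deviations of order $\sqrt\varepsilon$ [17]. Hasselmann [15] proposed to model $X$ by a diffusion with drift $\bar b$ and noise of order $\sqrt\varepsilon$. This was justified on bounded intervals in [18, 1]. For a one-dimensional slow variable coupled to an expanding map, it was justified up to times $\varepsilon^{-\alpha}$, $\alpha<1/2$, in [7]. Uniform-in-time estimates for slow-fast diffusions, such as [23], use the mixing of an $\varepsilon$-independent limit equation, which a conservative flow need not have.

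If $\bar b$ is conservative, the first integrals move only at times of order $1/\varepsilon$. For white noise perturbations this regime is well studied. The limit is a diffusion on the Reeb graph [12], on a graph with sticky vertices [9], or on an open book [13], and it can be described in general by Dirichlet forms [3, 2, 11]. For the system (1.1), limit theorems are known when $\bar b=0$ [8, 16] and in regions with action-angle coordinates [4, 14]. Yan [24] crossed a separatrix: he obtained the diffusion on the Reeb graph for a planar Hamiltonian driven by an autonomous nondegenerate diffusion, under a Hörmander condition. His proof rests on a Markov chain on the separatrix and on density estimates for it. It therefore needs both a stochastic fast motion and the planar picture.

In this article we prove that, whenever $\bar b$ preserves volume and the effective noise satisfies a controllability condition, the problem (1.1) reduces to the white noise problem. Theorem 2.2 shows that Hasselmann's approximation, with a drift correction of order $\varepsilon$, holds for all times. Theorem 2.4 is the resulting averaging principle, and Theorem 2.5 identifies the gluing conditions on surfaces. To our knowledge, these are the first results in which gluing conditions are derived from deterministic chaotic forcing, and the first for (1.1) on this time scale that need no information on the orbits of $\bar b$.

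We now describe the proof. Put $h=\sqrt\varepsilon$, and let $u$ solve the backward equation of the diffusion. In general $u$ is smooth only at scale $h$. The perturbed test function method [19] expresses the error as the time integral, along $X$, of a third-order term $h\,\kappa:(h\nabla)^3u$ and of terms of order $h^2$. At times of order $h^{-2}$ the direct bounds for these two contributions are $h^{-1}$ and $1$. Two observations improve both to nearly $h$.

(a) Every scaled derivative of $u$ is square integrable in time along $X$, with a nearly bounded norm. This follows from a pointwise Bernstein inequality, in a metric of the kind used in hypocoercivity [22], and from a self-improving estimate.

(b) The third-order term is essentially a divergence. Since $\bar b$ preserves volume, it produces no entropy. As in Nash's argument [20], the Fisher information of the diffusion, integrated in time and multiplied by $\varepsilon$, is then $O(|\log\varepsilon|)$. Integration by parts gains a factor $h$, up to logarithms.

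***Plan of the paper.*** Section 2 contains the assumptions and the results. In Section 3 we prove the derivative estimates and expand the dynamics to third order. Section 4 gives the approximation on intervals of length $1/\varepsilon$. In Section 5 we show that the diffusion mixes on that time scale. The theorems are proved in Section 6, and tightness in the Appendix.

## 2. Main results

Throughout, $M$ is a closed connected Riemannian manifold of dimension $d$, with volume $\lambda$ and $\lambda(M)=1$.

***Notation.***

(i) $\langle\cdot,\cdot\rangle$ is the scalar product of $L^2(\lambda)$, $\nabla$ is the covariant derivative, and a colon denotes contraction.

(ii) We put $h=\sqrt\varepsilon$, $D=h\nabla$, and, for functions and tensors,
$$[f]_k=\sum_{j=1}^k|D^jf|,\qquad \|f\|_{(k)}=\sup_M\big(|f|+[f]_k\big).$$
Note that $[f]_k$ is a function on $M$.

(iii) $N$ is the state space of the fast motion, and $\mu_x$ is its invariant measure when the slow variable is frozen at $x$. A bar denotes the average with respect to $\mu_x$. For a differential operator in $x$, the coefficients are averaged.

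(iv) $B=b\cdot\nabla$ and $\tilde B=B-\bar B$. The flow of $\bar b$ is $\Phi_t$, and $\mathrm{Lie}$ is the Lie derivative along $\bar b$.

***Assumptions.***

**(H1)** The fast motion is of one of the following two types.

*(a) Chaotic.* Let $\Omega$ be a shift-invariant Borel set of two-sided sequences in a Polish space, $S$ the shift, and $\nu$ an invariant probability measure. There are $C$ and $\theta<1$ such that, almost surely, the conditional law of $(\omega_j)_{j\ge n}$ given $(\omega_j)_{j\le0}$ is within $C\theta^n$ of the unconditional law in total variation.

Let $\ell$ be a positive measurable function on $\Omega$, bounded away from $0$ and $\infty$, with mean $\ell_0$. The flow $\xi_t$ on $N=\Omega\times[0,1)$ increases the second coordinate $\varphi$ at speed $1/\ell(\omega)$ and identifies $(\omega,1)$ with $(S\omega,0)$. The point $\xi_0$ has the invariant law $\mu_x\equiv\ell\,d\nu\,d\varphi/\ell_0$, and $\xi^\varepsilon_t=\xi_{t/\varepsilon}$. The field $b$ is measurable, each of its $x$-derivatives is bounded, and

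$$|\ell(\omega)-\ell(\omega')|+|b(x,\omega,\varphi)-b(x,\omega',\varphi)|\le C\theta^n\quad\text{if }\omega_j=\omega_j'\text{ for }|j|\le n.\tag{2.1}$$

*(b) Diffusive.* $N$ is a closed connected manifold and $b$ is smooth. The pair $(X,\xi^\varepsilon)$ has generator $B+\varepsilon^{-1}L_x$, where $L_x$ is an elliptic diffusion generator on $N$ with coefficients smooth on $M\times N$. The point $\xi_0^\varepsilon$ is arbitrary.

**(H2)** $\operatorname{div}\bar b=0$.

**Definition 2.1.** The Green–Kubo operator $\mathcal L$ is defined as follows. In case (a), let $V_0(\omega)=\ell(\omega)\int_0^1\tilde B(\omega,\varphi)\,d\varphi$ and

$$\mathcal L=\frac1{\ell_0}\int_\Omega\Big[\ell(\omega)^2\iint_{\varphi<\varphi'}\tilde B(\omega,\varphi)\tilde B(\omega,\varphi')\,d\varphi\,d\varphi'+\sum_{j\ge1}V_0(\omega)V_0(S^j\omega)\Big]d\nu,\tag{2.2}$$

where the series is integrated term by term. In case (b), let $\mathcal L=\overline{B\chi}$, where the vector field $\chi$ solves $L_x\chi=-\tilde B$, $\bar\chi=0$. In both cases we write
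$$\mathcal L=\tfrac12\operatorname{div}(a\nabla\,\cdot\,)+\beta\cdot\nabla,$$
with $a$ symmetric.

By interpolation, (2.1) also holds for each $x$-derivative of $b$, with $\theta^{1/2}$ in place of $\theta$. Hence the series in (2.2) converges exponentially fast in every $C^k$. The tensor $a$ is smooth and nonnegative, because $a(\eta,\eta)$ is the asymptotic variance of $\eta(b-\bar b)$. Our last assumption allows $a$ to be degenerate.

**(H3)** For some $t_*>0$, the tensor $\Sigma=\int_0^{t_*}\Phi_s^*a\,ds$ is positive definite on $M$.

Let $Y_t$ be the diffusion with generator $\bar B+\varepsilon\mathcal L$ and $Y_0=X_0$, and let $P_t$ be its semigroup. We assume (H1)–(H3) from now on.

**Theorem 2.2.** *For every $\delta>0$ there is $K$ with the following property. For each $m$ there is $C$ such that, for all small $\varepsilon$, all initial points, all times $0\le t_1\le\dots\le t_m<\infty$ and all smooth $f_i$,*

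$$\Big|\mathbf E\prod_{i=1}^mf_i(X_{t_i})-\mathbf E\prod_{i=1}^mf_i(Y_{t_i})\Big|\le C\varepsilon^{1/2-\delta}\prod_{i=1}^m\|f_i\|_{(K)}.$$

*In particular, the Wasserstein distance $W_1$ between the laws of $X_t$ and $Y_t$ is at most $C\varepsilon^{1/2-\delta}$ for all $t\ge0$.*

We next describe the limit on the time scale $1/\varepsilon$.

**Definition 2.3.** Let $\mathcal V=\{u\in H^1(M):\bar Bu=0\}$, let $\mathcal H$ be its closure in $L^2$, and let $\Pi$ be the orthogonal projection onto $\mathcal H$. Put
$$\mathcal E(u,v)=\int_M\Big(\tfrac12a(\nabla u,\nabla v)-(\beta\cdot\nabla u)\,v\Big)d\lambda.$$
For $u\in\mathcal V$, invariance gives $t_*\int a(\nabla u,\nabla u)=\int\Sigma(\nabla u,\nabla u)$. Thus $(\mathcal E,\mathcal V)$ is a closed sectorial form on $\mathcal H$. We denote its semigroup by $U_t$.

Let $\mathscr I$ be an algebra of smooth first integrals of $\bar b$ that contains the constants. Identifying the points that $\mathscr I$ does not separate gives a compact metrizable space $\Gamma$ and a projection $\pi:M\to\Gamma$. We regard functions on $\Gamma$ as functions on $M$. By the Stone–Weierstrass theorem, $\mathscr I$ is dense in $C(\Gamma)$.

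**Theorem 2.4.** *Let $X_0$ be independent of $\xi_0^\varepsilon$ and have a density $\rho\in L^2$.*

*(i) For all $f\in C(M)$ and $\psi\in L^1(0,\infty)$, as $\varepsilon\to0$,*
$$\int_0^\infty\psi(t)\,\mathbf Ef(X_{t/\varepsilon})\,dt\to\int_0^\infty\psi(t)\langle\rho,U_t\Pi f\rangle\,dt.$$

*(ii) If $\mathscr I$ is dense in $\mathcal H$, then $\pi(X_{t/\varepsilon})$ converges weakly in $C([0,\infty),\Gamma)$ to the Markov process with semigroup $U_t$ and initial law $\pi_*(\rho\lambda)$.*

*(iii) If, in addition, $U_t$ preserves $C(\Gamma)$, then the convergence also holds from each fixed initial point $x$, and the limit starts at $\pi(x)$.*

Now let $M$ be an oriented surface and $\bar b=\nabla^\perp H$, with $H$ a Morse function. Let $\Gamma$ be the Reeb graph, with coordinate $z=H$ on each edge $I_k$, and let $\gamma_k(z)$ be the corresponding closed orbit. Define

$$T_k=\oint_{\gamma_k(z)}\frac{dl}{|\nabla H|},\qquad A_k=\frac1{T_k}\oint_{\gamma_k(z)}\frac{a(\nabla H,\nabla H)}{|\nabla H|}\,dl,\qquad B_k=\frac1{T_k}\oint_{\gamma_k(z)}\frac{\mathcal LH}{|\nabla H|}\,dl.$$

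**Theorem 2.5.** *For every initial point $x$, the process $\pi(X_{t/\varepsilon})$ converges weakly in $C([0,\infty),\Gamma)$ to the Feller diffusion started at $\pi(x)$ whose generator equals $\frac12A_ku''+B_ku'$ on $I_k$. The domain consists of those $u\in C(\Gamma)$ that are $C^2$ inside the edges, for which this expression extends continuously to $\Gamma$, and which satisfy*

$$\sum_{I_k\sim O}\pm\, p_k\lim_{z\to O}u_k'(z)=0,\qquad p_k=\lim_{z\to O}A_kT_k>0,\tag{2.3}$$

*at each interior vertex $O$. The sum is over the edges ending at $O$, and the sign is $+$ if $H$ increases along $I_k$ away from $O$.*

**Remark 2.6 (hyperbolic flows).** Case (a) includes the restriction of an Axiom A flow to any nontrivial basic set, with any Hölder equilibrium state, provided $b$ is Hölder continuous in the fast variable. Indeed, such a flow is a Hölder factor of a suspension over a mixing subshift with a Gibbs measure [6], and Gibbs measures are exponentially $\psi$-mixing [5, Chapter 1]. The flow itself need not be mixing. In this case (2.2) is the operator found in [16].

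**Remark 2.7 (higher dimensions).** Let $\mathbf H=(H_1,\dots,H_n)$ be smooth first integrals. Consider the functions $\psi(\mathbf H)1_O$, where $\psi$ is smooth and compactly supported in an open ball and $O$ is a component of the preimage of that ball. They are smooth first integrals, and they separate the connected components of the level sets of $\mathbf H$. For the algebra that they generate, $\Gamma$ is the space of these components. Part (ii) of Theorem 2.4 then applies as soon as every invariant $L^2$ function is a function on $\Gamma$. This covers integrable systems with almost all tori nonresonant, where $\Gamma$ is the open book, and systems that are ergodic on almost all components of the energy surfaces. Part (i) needs no such information.

**Remark 2.8 (the plane).** Let $H$ be a Morse function on $\mathbb R^2$ that tends to $+\infty$ and has finitely many critical points. As in [24, Section 3.1], a large sublevel set can be embedded in a sphere. Outside that set we add an independent nondegenerate perturbation. In case (a) this is done by attaching independent signs to each symbol, and in case (b) by multiplying $N$ by a torus. Theorem 2.5 then holds for the planar process stopped on leaving the sublevel set. In case (b) this gives the stopped form of the theorem of [24], without its Hörmander condition.

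It also covers the oscillator $\ddot q+V'(q)=g(\xi_{t/\varepsilon})$, where $g$ has mean zero and asymptotic variance $\sigma^2>0$. Here $\mathcal L=\frac12\sigma^2\partial_p^2$ is degenerate. However, a covector carried by the flow satisfies $\dot\eta_p=-\eta_q$, so (H3) holds. The weights in (2.3) are $\sigma^2\oint p\,dq$.

**Remark 2.9.** In case (a) the slow variable does not act back on the fast one. Fully coupled deterministic systems are not treated here.

## 3. Preliminaries

### 3.1. Conventions

We always take $\varepsilon$ small. Constants $C,c>0$ do not depend on $\varepsilon$, on initial points or on times. The letter $\Lambda$ stands for a bound $C|\log\varepsilon|^C$ that may change from line to line. We put
$$\mathcal T=\partial_t+\bar B,\qquad\mathcal M=\mathcal T+\varepsilon\mathcal L.$$
Under $\mathbf E$, time integrands are evaluated at $(r,X_r,\xi_r^\varepsilon)$. Under $\mathbf E^Y_{s,x}$, they are evaluated at $(r,Y_r)$, with $Y_s=x$.

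We use two results of Oleinik (see [21, Section 3.2]). First, the backward and forward equations of $Y$ have smooth solutions for smooth data. Second, since $a\ge0$ is smooth, every symmetric tensor $w$ satisfies
$$|(\nabla_la^{ij})w_{ij}|^2\le C\operatorname{tr}(waw).\tag{3.1}$$

For $x\in M$, let $\rho_x$ be a convex combination of the constant $1$, with weight $\varepsilon^2$, and a smooth bump of width $\varepsilon^2$ at $x$. It is a probability density, and
$$\rho_x\ge\varepsilon^2,\qquad\|\rho_x\|_{C^1}\le\varepsilon^{-C},\qquad|\langle\rho_x,f\rangle-f(x)|\le C\varepsilon^{3/2}\|f\|_{(1)}.\tag{3.2}$$

### 3.2. Derivative estimates

Assumption (H3) is used mainly through the next two lemmas.

**Lemma 3.1.** *Every smooth contravariant tensor field $\kappa$ of positive rank can be written as $\kappa=a\kappa'+\mathrm{Lie}\,\kappa''$, where $a$ acts on the first index. The maps $\kappa\mapsto\kappa',\kappa''$ are bounded in each $C^k$.*

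*Proof.* Let $\zeta=\Sigma^{-1}\kappa$ and $\sigma_s=a\,\Phi_{-s}^*\zeta$. Then
$$\kappa=\int_0^{t_*}\Phi_s^*\sigma_s\,ds=\int_0^{t_*}\sigma_s\,ds+\mathrm{Lie}\int_0^{t_*}\!\!\int_0^s\Phi_r^*\sigma_s\,dr\,ds.\qquad\square$$

Define $Q=\int_0^{t_*}(t_*-s)\Phi_s^*a\,ds$. By (H3), $Q$ is positive definite. Integration by parts gives
$$\mathrm{Lie}\,Q=\Sigma-t_*a.\tag{3.3}$$

**Lemma 3.2.** *For each $k\ge1$ there are constants $\gamma_j>0$ such that, for every smooth $u(t,x)$, the function*
$$G_k=u^2+\sum_{j=1}^k\gamma_jQ^{\otimes j}(D^ju,D^ju)$$
*satisfies, with $F=\mathcal Mu$,*
$$\mathcal MG_k\ge c[u]_k^2+2uF-C[F]_k^2.\tag{3.4}$$

*Proof.* For $j\ge0$ put
$$g_j=Q^{\otimes j}(D^ju,D^ju),\qquad q_j=(a\otimes Q^{\otimes j})(D^{j+1}u,D^{j+1}u).$$
Then $\mathcal Mg_0=q_0+2uF$.

Let $j\ge1$. Write $\mathcal L=\frac12a:\nabla^2+\beta'\cdot\nabla$, and let it act on tensors by this formula. Commuting $\nabla^j$ with $\bar B$ replaces $\bar B$ by $\mathrm{Lie}$, up to derivatives of $u$ of orders $1,\dots,j-1$. Commuting it with $\mathcal L$ produces derivatives of orders $1,\dots,j$, and terms $\nabla a:\nabla^2\nabla^{j-1}u$, to which (3.1) applies. Hence
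$$(\partial_t+\mathrm{Lie}+\varepsilon\mathcal L)D^ju=D^jF+O\big(h[u]_j+h\sqrt{q_j}\big).$$
The product rule now gives
$$\mathcal Mg_j=q_j+(\mathrm{Lie}\,Q^{\otimes j})(D^ju,D^ju)+O\Big(\sqrt{g_j}\,\big(|D^jF|+h[u]_j+h\sqrt{q_j}\big)\Big).$$
By (3.3), the second term is at least $cg_j-Cq_{j-1}-Ch^2[u]_j^2$. Here we used that permuting the indices of $\nabla^ju$ changes it only by derivatives of lower order. Therefore
$$\mathcal Mg_j\ge c_jg_j+\tfrac12q_j-C_j\big(q_{j-1}+h[u]_j^2+|D^jF|^2\big).$$
Choose $\gamma_0=1$ and $\gamma_jC_j\le\gamma_{j-1}/2$, and sum over $j$. The terms $q_{j-1}$ are absorbed, and so are the terms $h[u]_j^2$ when $h$ is small. $\square$

We record three consequences for $u$ defined on $[s,t]\times M$. At a maximum point of $G_k$ with time coordinate less than $t$, we have $\mathcal MG_k\le0$. Hence
$$\sup_r\|u(r)\|_{(k)}\le C\Big(\|u(t)\|_{(k)}+\sup|u|+\sup_r\|F(r)\|_{(k)}\Big).\tag{3.5}$$
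If $F=0$, then $\mathcal MG_k\ge c(G_k-\sup u^2)$, and the maximum principle gives
$$\|P_tf\|_{(k)}\le C\sup|f|+Ce^{-ct}\|f\|_{(k)}.\tag{3.6}$$
Finally, Dynkin's formula gives
$$\mathbf E^Y_{s,x}\int_s^t[u]_k^2\le C\Big(\|u(t)\|_{(k)}^2+\Big|\mathbf E^Y_{s,x}\int_s^tuF\Big|+\mathbf E^Y_{s,x}\int_s^t[F]_k^2\Big).\tag{3.7}$$

### 3.3. Expansion of the dynamics

We first fix a class $\mathcal C$ of coefficients. In case (b), it consists of the smooth functions on $M\times N$. In case (a), it consists of the families $\phi^\varepsilon(x,\omega,\varphi)$ with two properties:

- each $x$-derivative of $\phi^\varepsilon$, including the one of order zero, is bounded by some $\Lambda$;
- for some $A\ge2$, changing the symbols $\omega_j$ with $|j|>|\log\varepsilon|^A$ changes each such derivative by $O(\varepsilon^\infty)$, that is, by less than any power of $\varepsilon$.

In both cases $\mathcal C$ is an algebra, is closed under $x$-derivatives, and contains the components of $b$.

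In this subsection, an *operator* is a differential operator in $x$ with coefficients in $\mathcal C$ and no term of order zero. It is *centered* if its average vanishes. A *weight at time $s$* is a product $W=\prod_{i\le m}f_i(X_{s_i})$ with $s_i\le s$ and $\|f_i\|_{(1)}\le1$. Constants may depend on $m$.

**Lemma 3.3.** *For each centered operator $\mathsf P$ of order $k\le3$ there is a centered operator $\widehat{\mathsf P}$ of order at most $k$ such that, for $0\le s\le t\le s+1/\varepsilon$ and smooth $w(r,x)$,*
$$\int_s^t\mathsf Pw\,dr=\varepsilon\int_s^t(\mathcal T+\tilde B)\widehat{\mathsf P}w\,dr+\varepsilon\mathcal B(w)+\mathcal N(w).\tag{3.8}$$
*The random terms $\mathcal B$ and $\mathcal N$ are linear in $w$. We have $|\mathcal B(w)|\le\Lambda h^{-k}\sup_r[w]_k(r,X_r)$, the supremum being over $r\in[s,t]$ within distance $\varepsilon$ of $s$ or $t$. For each weight $W$ at time $s$,*
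$$|\mathbf E\,W\mathcal N(w)|\le C\varepsilon^{10}\sup\big([w]_4+[\mathcal Tw]_4\big).\tag{3.9}$$
*Moreover, $\chi=\widehat{\tilde B}$ satisfies $\overline{B\chi}=\mathcal L+O(\varepsilon^\infty)$, coefficient by coefficient.*

*Proof.* In case (b), solve $L_x\widehat{\mathsf P}=-\mathsf P$ coefficient by coefficient, with zero average. The solution is smooth on $M\times N$. Itô's formula for $\varepsilon\widehat{\mathsf P}w$ gives (3.8), with $\mathcal N$ a martingale increment.

In case (a), let $n=\lceil|\log\varepsilon|^A\rceil$, with $A$ chosen for the coefficients of $\mathsf P$. Let $V(\omega)=\ell(\omega)\int_0^1\mathsf P(\omega,\varphi)\,d\varphi$, so that $\int V\,d\nu=0$. Define $\widehat{\mathsf P}$ by subtracting the average from
$$\ell(\omega)\int_\varphi^1\mathsf P(\omega,\varphi')\,d\varphi'+\sum_{j=1}^{3n}V(S^j\omega).$$
Its coefficients belong to $\mathcal C$. For $\mathsf P=\tilde B$, the average $\overline{B\chi}=\overline{\tilde B\chi}$ is (2.2) with the series cut at $3n$. This proves the last assertion.

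Let $\xi_0=(\omega,\varphi_0)$, and let $t_i$ be the time at which $\xi^\varepsilon$ reaches $(S^i\omega,0)$. Between these times, the function $r\mapsto\varepsilon\widehat{\mathsf P}(\xi_r^\varepsilon)$ has derivative $-\mathsf P$. At $t_i$ it jumps by $\varepsilon V(S^{i+3n}\omega)$.

Choose a function $0\le\psi\le1$ with Lipschitz constant $2/\varepsilon$, equal to $1$ on $[s+\varepsilon,t-\varepsilon]$ and to $0$ outside $[s+\varepsilon/2,t-\varepsilon/2]$. Differentiating $\varepsilon\widehat{\mathsf P}w$ along the trajectory gives (3.8) with
$$\mathcal N(w)=\varepsilon\sum_i\psi(t_i)\big(V(S^{i+3n}\omega)w\big)(t_i,X_{t_i}).$$
The term $\mathcal B$ collects the values at $s$ and $t$ and a bounded number of jumps near these times.

To prove (3.9), fix $\varphi_0$ and integrate with respect to $\nu$, with the additional factor $\ell(\omega)/\ell_0$. Suppose that $\omega_j=\omega'_j$ for all $j\le i+n$. During the $j$-th passage through $[0,1)$, the pair (time, position) solves
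$$\frac{d(r,X)}{d\varphi}=\varepsilon\,\ell(S^j\omega)\big(1,\,b(X,S^j\omega,\varphi)\big).$$
For $j\le i$, the right-hand sides for $\omega$ and $\omega'$ differ by at most $C\varepsilon\theta^{i+n-j}$. By Grönwall's inequality, up to the start of passage $i$ the two solutions differ by at most
$$C\varepsilon\sum_{j\le i}\theta^{i+n-j}e^{C\varepsilon(i-j)}\le C\varepsilon\theta^n=O(\varepsilon^\infty).$$
This bound is uniform in $i$.

Condition on $(\omega_j)_{j\le i+n}$. If $t_i(\omega)\notin[s,t]$, the $i$-th term of $\mathcal N$ vanishes on the whole conditioning class. If $t_i(\omega)\in[s,t]$, then $t_i$, $X_{t_i}$, $W$ and $\ell(\omega)$ are constant on the class up to $O(\varepsilon^\infty)$. Also, up to $O(\varepsilon^\infty)$, the centered operator $V(S^{i+3n}\omega)$ depends only on the symbols with $j\ge i+2n$. By the mixing assumption, the conditional expectation of the $i$-th term, multiplied by $W\ell(\omega)$, is at most
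$$O(\varepsilon^\infty)\,1_{\{t_i\in[s,t]\}}\sup\big([w]_4+[\mathcal Tw]_4\big).$$
At most $C\varepsilon^{-2}$ of the times $t_i$ lie in $[s,t]$, so summation gives (3.9). $\square$

Write $\{w\}=[w]_4+[\mathcal Tw]_4+[\mathcal T^2w]_4$.

**Proposition 3.4.** *There is a tensor field $\kappa=\kappa^\varepsilon$ on $M$, each derivative of which is bounded by some $\Lambda$, such that the following holds with $\mathcal R=\kappa:D^3$. For $s,t,w,W$ as in Lemma 3.3,*
$$\Big|\mathbf E\,W\Big(w(t,X_t)-w(s,X_s)-\int_s^t(\mathcal M+h\mathcal R)w\,dr\Big)\Big|\le\Lambda\Big(h\sup\{w\}+h^2\,\mathbf E\int_s^t\{w\}\,dr\Big).\tag{3.10}$$

*Proof.* For two integrands, write $\simeq$ if their integrals over $[s,t]$, multiplied by $W$, have expectations that differ by at most the right-hand side of (3.10).

If $\mathsf P$ has order $k\le4$ and $i\le2$, then $|\varepsilon^j\mathsf P\mathcal T^iw|\le\Lambda h^{2j-k}\{w\}$. Thus $\varepsilon^j\mathsf P\mathcal T^iw\simeq0$ when $2j-k\ge2$. Note also that $\mathcal T\mathsf P=\mathsf P\mathcal T+[\bar B,\mathsf P]$, where the commutator has order at most $k$. In each use of Lemma 3.3 below, the contributions of $\mathcal B$ and $\mathcal N$ are at most $\Lambda h\sup\{w\}$.

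The derivative of $w(r,X_r)$ is $\mathcal Tw+\tilde Bw$. By Lemma 3.3,
$$\tilde Bw\simeq\varepsilon(\mathcal T+\tilde B)\chi w\simeq\varepsilon\mathcal Lw+\varepsilon\mathsf P_2w+\varepsilon\chi\mathcal Tw,\qquad\mathsf P_2=B\chi-\chi\bar B-\overline{B\chi}.$$
Both $\mathsf P_2$ and $\chi$ are centered, so the lemma applies again:
$$\varepsilon\mathsf P_2w+\varepsilon\chi\mathcal Tw\simeq\varepsilon^2(\mathcal T+\tilde B)\big(\widehat{\mathsf P}_2w+\widehat\chi\,\mathcal Tw\big)\simeq\varepsilon^2\mathsf P_3w,\qquad\mathsf P_3=\tilde B\,\widehat{\mathsf P}_2.$$
A third application turns $\varepsilon^2(\mathsf P_3-\overline{\mathsf P}_3)w$ into terms with $j=3$ and $k\le4$, which are $\simeq0$. Finally, let $\kappa$ be the leading coefficient of $\overline{\mathsf P}_3$. Then $\varepsilon^2\overline{\mathsf P}_3w\simeq h\,\kappa:D^3w$. $\square$

## 4. Diffusion approximation on intervals of length $1/\varepsilon$

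In this section $0\le s\le t\le s+1/\varepsilon$, and functions are defined on $[s,t]\times M$. Put
$$\mathsf C(\phi)=\sup_{r,x}\Big(\mathbf E^Y_{r,x}\int_r^t\phi^2\Big)^{1/2},\qquad|\!|\!|w|\!|\!|_k=\sup_r\|w(r)\|_{(k)}+\mathsf C([w]_k).$$
The next lemma is where the preservation of volume enters.

**Lemma 4.1.** *For every smooth time-dependent one-form $e$,*
$$\sup_{r,x}\Big|\mathbf E^Y_{r,x}\int_r^th\operatorname{div}(ae)\Big|\le\Lambda\Big(\mathsf C(|e|)+\sup_r\|e(r)\|_{(2)}\Big).$$

*Proof.* Denote the expectation by $v(r,x)$. By (3.5), $\|v(r)\|_{(1)}\le C\varepsilon^{-1}\sup\|e\|_{(2)}$. In view of (3.2), it suffices to estimate $\langle\rho_x,v(r)\rangle$.

Let $p$ be the density of $Y$ started with density $\rho_x$ at time $r$. It is smooth, and it is positive by the maximum principle. Since $\operatorname{div}\bar b=0$, its time derivative satisfies
$$\Big(\int p\log p\,d\lambda\Big)'=-\frac\varepsilon2\int\frac{a(\nabla p,\nabla p)}p\,d\lambda-\varepsilon\int p\operatorname{div}\beta\,d\lambda.$$
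The entropy is nonnegative, and initially it is at most $C|\log\varepsilon|$. Hence
$$\varepsilon\int_r^t\!\!\int\frac{a(\nabla p,\nabla p)}p\le C|\log\varepsilon|.$$
Integration by parts and the Cauchy–Schwarz inequality give
$$|\langle\rho_x,v(r)\rangle|=h\Big|\int_r^t\!\!\int a(\nabla p,e)\Big|\le C|\log\varepsilon|^{1/2}\Big(\int_r^t\!\!\int p\,|e|^2\Big)^{1/2}\le\Lambda\,\mathsf C(|e|).\qquad\square$$

To use this lemma, decompose the tensor of Proposition 3.4 as $\kappa=a\kappa'+\mathrm{Lie}\,\kappa''$ by Lemma 3.1. Set
$$\mathcal R_1w=h\operatorname{div}(a\,\kappa':D^2w),\qquad\mathcal R_2w=\kappa'':D^3w.$$
Then
$$\mathcal R=\mathcal R_1+[\mathcal M,\mathcal R_2]+h\mathcal R_3,\qquad|\mathcal R_3w|\le\Lambda[w]_4.\tag{4.1}$$
Indeed, $\mathcal R_1$ and $[\mathcal T,\mathcal R_2]$ differ from $(a\kappa'):D^3$ and $(\mathrm{Lie}\,\kappa''):D^3$ by $h^3$ times operators of order two. The commutator $[\varepsilon\mathcal L,\mathcal R_2]$ is $h^5$ times an operator of order four. None of these operators has a term of order zero.

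**Lemma 4.2.** *If $\mathcal Mv=-h\mathcal R_1w$ and $v(t)=0$, then $|\!|\!|v|\!|\!|_k\le\Lambda h\,|\!|\!|w|\!|\!|_{k+3}$ for each $k\ge2$.*

*Proof.* Assume that $|\!|\!|w|\!|\!|_{k+3}=1$. Put $e=\kappa':D^2w$ and $F=-h\mathcal R_1w$. Lemma 4.1 gives $\sup|v|\le\Lambda h$, and then (3.5) gives $\sup_r\|v(r)\|_{(k)}\le\Lambda h$.

We estimate $\mathsf C([v]_k)$ by (3.7). We have $\mathsf C([F]_k)\le\Lambda h$ and
$$vF=-h^2\operatorname{div}(a\,ve)+h\,a(Dv,e).$$
By Lemma 4.1, applied to the form $ve$, the first term contributes at most $\Lambda h^2$. By the Cauchy–Schwarz inequality, the second contributes at most $\Lambda h\,\mathsf C([v]_k)$. Thus $\mathsf C([v]_k)^2\le\Lambda h^2+\Lambda h\,\mathsf C([v]_k)$, which proves the lemma. $\square$

We also need the analogue of (3.7) along the true trajectory.

**Lemma 4.3.** *Let $u(r)=P_{t-r}f$, where $\|f\|_{(k+8n)}\le1$. Then*
$$J_k:=\mathbf E\int_s^t[u]_k^2\,dr\le\Lambda\,\varepsilon^{-2^{-n}}.$$

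*Proof.* By (3.6), $\|u(r)\|_{(k+8n)}\le C$. In particular $J_{k+8n}\le C/\varepsilon$.

Let $j\le k+8(n-1)$, and let $G_j$ be the function of Lemma 3.2. Since $\mathcal Tu=-\varepsilon\mathcal Lu$, each application of $\mathcal T$ costs at most two derivatives $D$. Every term in $\{G_j\}$ contains at least one differentiated factor $u$. Hence $\{G_j\}\le C[u]_{j+8}$.

Apply (3.10) with $w=G_j$ and $W=1$. Using (3.4) and $t-s\le h^{-2}$, we obtain
$$cJ_j\le\mathbf E\int_s^t\mathcal MG_j\,dr\le\Lambda+\Lambda h\,\mathbf E\int_s^t[u]_{j+8}\,dr\le\Lambda\big(1+\sqrt{J_{j+8}}\big).$$
Iterating this inequality $n$ times gives the result. $\square$

**Proposition 4.4.** *For each $\delta>0$ there is $K$ such that, for every weight $W$ at time $s$,*
$$\big|\mathbf E\,W\big(f(X_t)-P_{t-s}f(X_s)\big)\big|\le C\varepsilon^{1/2-\delta}\|f\|_{(K)}.$$

*Proof.* Choose $n$ with $2^{-n}<\delta$, let $K=18+8n$, and assume that $\|f\|_{(K)}=1$. Put $u(r)=P_{t-r}f$. By (3.6) and (3.7), $|\!|\!|u|\!|\!|_K\le C$. Define $v_1$ and $v_2$ by
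$$\mathcal Mv_1=-h\mathcal R_1u,\qquad\mathcal Mv_2=-h\mathcal R_1v_1,\qquad v_1(t)=v_2(t)=0.$$
Lemma 4.2 gives $|\!|\!|v_1|\!|\!|_{15}\le\Lambda h$ and $|\!|\!|v_2|\!|\!|_{12}\le\Lambda h^2$.

Let $z=u+v_1+v_2$ and $w=z-h\mathcal R_2z$. Then $\sup|w-u|\le\Lambda h$. By (4.1),
$$(\mathcal M+h\mathcal R)w=h\mathcal R_1v_2+h^2\mathcal R_2\mathcal R_1(u+v_1)+h^2(\mathcal R_3-\mathcal R\mathcal R_2)z.$$
The absolute value of this expression is at most $\Lambda h^2([u]_6+h)$. Using the equations for $u,v_1,v_2$ to eliminate $\mathcal T$, we also get $\{w\}\le\Lambda([u]_{11}+h)$. Therefore (3.10) yields
$$\big|\mathbf E\,W\big(u(t,X_t)-u(s,X_s)\big)\big|\le\Lambda h+\Lambda h^2\,\mathbf E\int_s^t\big([u]_{11}+h\big)dr\le\Lambda h\big(1+\sqrt{J_{11}}\big).$$
Lemma 4.3 completes the proof. $\square$

## 5. Exponential convergence of the diffusion

To pass to unbounded times, we show that $Y$ forgets its initial point on the time scale $1/\varepsilon$. Write $\operatorname{osc}f=\max f-\min f$.

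**Lemma 5.1.** *For each $\tau>0$ and all $\varepsilon\le\varepsilon_0(\tau)$,*
$$\sup|P_{\tau/\varepsilon}f|\le C_\tau\big(\|f\|_{L^4}+h\|f\|_{(3)}\big).\tag{5.1}$$
*Moreover, there are $\tau>0$ and $c>0$ such that*
$$\operatorname{osc}P_{\tau/\varepsilon}f\le(1-c)\operatorname{osc}f+Ch\|f\|_{(3)}.\tag{5.2}$$

*Proof.* By Lemma 3.1, $\beta=ae+[\bar b,Z]$ for a one-form $e$ and a vector field $Z$. Replacing $\beta$ by $0$ and by $ae$ gives operators $\mathcal M^0,\mathcal M^1$. Let $P^0,P^1$ be the corresponding semigroups at time $\tau/\varepsilon$. Section 3.2 applies to both.

**Step 1: the semigroup $P^0$.** Let $1+q(r)$ be the density at time $r$ of the corresponding diffusion started from $\rho_x$. Then
$$\partial_rq=-\bar Bq+\tfrac\varepsilon2\operatorname{div}(a\nabla q).$$
After time reversal, this is a backward equation for the field $-\bar b$, which also satisfies (H3). Let $y(r)$ be the integral over $M$ of the associated function $G_1$. Then $y$ is comparable to $\|q\|_{L^2}^2+\varepsilon\|\nabla q\|_{L^2}^2$, and (3.4) gives $y'\le-c\varepsilon\|\nabla q\|_{L^2}^2$.

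Since $q$ has mean zero and $\|q\|_{L^1}\le2$, Nash's inequality gives $\|q\|_{L^2}^{2+4/d}\le C\|\nabla q\|^2_{L^2}$. Distinguishing which of the two terms of $y$ is larger, we find
$$y'\le-c\,y\min(1,\varepsilon y^{2/d}).$$
Initially $y\le\varepsilon^{-C}$. Hence $y\le\varepsilon^{-d/2}$ after time $C|\log\varepsilon|$, and from then on $(y^{-2/d})'\ge c\varepsilon$. Thus $y(\tau/\varepsilon)\le C\tau^{-d/2}$, with $C$ independent of $\tau$. By (3.2) and (3.6),
$$\Big|P^0f-\int f\,d\lambda\Big|\le C\tau^{-d/4}\|f\|_{L^2}+\varepsilon\|f\|_{(1)}.\tag{5.3}$$

**Step 2: the semigroup $P^1$.** If $\mathcal M^1u=0$, then
$$\mathcal M^0u^2=\varepsilon a(\nabla u,\nabla u)-2\varepsilon u\,a(e,\nabla u)\ge-C\varepsilon u^2.$$
The same bound holds with the two operators exchanged. By the maximum principle,
$$(P^1f)^2\le e^{C\tau}P^0f^2,\qquad(P^0f)^2\le e^{C\tau}P^1f^2.$$
The first inequality and (5.3) give (5.1) for $P^1$.

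For (5.2), we may assume that $\min f=0$, $\max f=1$ and $\int f\ge1/2$. Fix $\tau$ such that $C\tau^{-d/4}\le1/8$ in (5.3). If $\varepsilon\|f\|_{(1)}>1/8$, there is nothing to prove. Otherwise $P^0f\ge1/4$, so that $P^1f\ge P^1f^2\ge e^{-C\tau}/16$. This gives (5.2) for $P^1$.

**Step 3: comparison of $P^1$ with $P$.** Regard $Z$ as a first-order operator, so that $\mathcal M=\mathcal M^1+\varepsilon[\bar B,Z]$. Let $\mathcal M^1u=0$ on $[0,\tau/\varepsilon]$, with terminal value $f$ and $\|f\|_{(3)}=1$. Then $F=\mathcal Mu$ satisfies $|F|\le Ch[u]_1$ and $[F]_2\le Ch$. Hence (3.7) and the Cauchy–Schwarz inequality give
$$\mathbf E^Y_{0,x}\int_0^{\tau/\varepsilon}[u]_2^2\le C_\tau.$$
In $\mathcal M(u-\varepsilon Zu)$ the terms $\varepsilon[\bar B,Z]u$ cancel. What remains is $\varepsilon^2$ times an operator of order two without zero-order term, applied to $u$. It is therefore bounded by $Ch^2[u]_2$. Since $|\varepsilon Zu|\le Ch$, Dynkin's formula gives $\sup|P_{\tau/\varepsilon}f-P^1f|\le C_\tau h$. Both estimates follow. $\square$

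**Corollary 5.2.** *For $K\ge3$ and $t\ge0$,*
$$\inf_{\alpha\in\mathbb R}\|P_tf-\alpha\|_{(K)}\le Ce^{-c\varepsilon t}\|f\|_{(K)}.$$

*Proof.* Take $\tau$ as in (5.2), and put $|f|_K=\sup[f]_K$. Applying (5.2) and (3.6) to $f-\min f$, we get
$$\operatorname{osc}P_{\tau/\varepsilon}f\le(1-c+Ch)\operatorname{osc}f+Ch|f|_K,\qquad|P_{\tau/\varepsilon}f|_K\le C\operatorname{osc}f+Ch|f|_K.$$
For a small fixed $\eta>0$, the operator $P_{\tau/\varepsilon}$ therefore contracts the seminorm $\operatorname{osc}f+\eta|f|_K$ by the factor $1-c/2$. Intermediate times are covered by (3.6). $\square$

## 6. Proof of the main results

*Proof of Theorem 2.2.* Let $0\le s\le t$ be arbitrary, and put $r_j=\max(s,t-j/\varepsilon)$. Apply Proposition 4.4 on $[r_{j+1},r_j]$ to the function $P_{t-r_j}f$ minus a suitable constant. By Corollary 5.2, the error on that interval is at most $Ce^{-cj}\varepsilon^{1/2-\delta}\|f\|_{(K)}$. Summing over $j$ shows that Proposition 4.4 holds with no restriction on $t-s$.

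Normalize so that $\|f_i\|_{(K)}\le1$, and take $W=\prod_{i<m}f_i(X_{t_i})$. We may then replace $f_m(X_{t_m})$ by $P_{t_m-t_{m-1}}f_m(X_{t_{m-1}})$, with error $C\varepsilon^{1/2-\delta}$. By (3.6), $\|f_{m-1}P_{t_m-t_{m-1}}f_m\|_{(K)}\le C$. The first assertion follows by induction on $m$.

For the second, a $1$-Lipschitz function that vanishes at some point lies within $Ch$ of its mollification at scale $h$. The norm $\|\cdot\|_{(K)}$ of this mollification is bounded. $\square$

*Proof of Theorem 2.4.* By Theorem 2.2, it suffices to find the limits of the finite-dimensional distributions of $Y_{t/\varepsilon}$, and to prove tightness for $X$. The resolvent limit below is known for elliptic diffusions with large incompressible drift (see [11] and, for related results, [3, 2]). We include a proof that allows a degenerate $a$ and an arbitrary $\beta$.

Let $U_t^\varepsilon=P_{t/\varepsilon}$, and let $R^\varepsilon_\alpha$ and $R_\alpha$ be the resolvents of $U_t^\varepsilon$ and $U_t$. Fix $\alpha>\frac12\sup|\operatorname{div}\beta|$, and put $\mathcal E_\alpha=\mathcal E+\alpha\langle\cdot,\cdot\rangle$. For smooth $u$,
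$$\langle(\alpha-\varepsilon^{-1}\bar B-\mathcal L)u,u\rangle=\mathcal E_\alpha(u,u)=\int\Big((\alpha+\tfrac12\operatorname{div}\beta)u^2+\tfrac12a(\nabla u,\nabla u)\Big)d\lambda.\tag{6.1}$$
In particular, $\|U_t^\varepsilon\|_{L^2\to L^2}\le e^{\alpha t}$.

Let $f$ be smooth and $u^\varepsilon=R_\alpha^\varepsilon f$, which is smooth by (3.6). By (6.1), $u^\varepsilon$ and $a^{1/2}\nabla u^\varepsilon$ are bounded in $L^2$. Let $u$ be a weak limit point of $u^\varepsilon$. Multiplying the resolvent equation by $\varepsilon$ shows that $u$ is invariant under the flow.

For smooth one-forms $e$, we have $|\langle u,\operatorname{div}(ae)\rangle|\le C\|e\|_{L^2}$. By invariance, the same bound holds with $\Phi_s^*a$ in place of $a$ for $0\le s\le t_*$, and hence with $\Sigma$ in place of $a$. Thus $u\in\mathcal V$. Testing against the fields $a^{1/2}e$ shows that $a^{1/2}\nabla u^\varepsilon$ converges weakly to $a^{1/2}\nabla u$.

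Now test the resolvent equation with $v\in\mathcal V$. The term containing $\bar B$ vanishes, and the drift term equals $\langle u^\varepsilon,\operatorname{div}(\beta v)\rangle$. In the limit, $\mathcal E_\alpha(u,v)=\langle f,v\rangle$, that is, $u=R_\alpha\Pi f$. Moreover,
$$\mathcal E_\alpha(u^\varepsilon,u^\varepsilon)=\langle f,u^\varepsilon\rangle\to\langle f,u\rangle=\mathcal E_\alpha(u,u).$$
By (6.1), the convergence is strong. By density,
$$R_\alpha^\varepsilon f\to R_\alpha\Pi f\quad\text{in }L^2,\qquad f\in L^2.\tag{6.2}$$
The Trotter–Kato theorem [10, Theorem 1.6.1] then gives
$$U^\varepsilon_tf\to U_tf\quad\text{in }L^2,\qquad f\in\mathcal H,\ t\ge0.\tag{6.3}$$

(i) The functions $t\mapsto\langle\rho,U_t^\varepsilon f\rangle$ are uniformly bounded. By (6.2), each of their weak-$*$ limit points has the same Laplace transform as $\langle\rho,U_t\Pi f\rangle$. This proves (i).

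(ii) Here $\mathcal H=L^2(\Gamma,\pi_*\lambda)$, which is stable under multiplication by elements of $\mathscr I$. For $f_i\in\mathscr I$, repeated use of (6.3) gives
$$\mathbf E\prod_if_i(Y_{t_i/\varepsilon})\to\big\langle\rho,\,U_{t_1}(f_1U_{t_2-t_1}(f_2\cdots))\big\rangle.$$
By Theorem 2.2 the same holds for $X$. Together with Lemma A.1, this proves (ii).

(iii) It suffices to show that $U_t^\varepsilon f\to U_tf$ uniformly on $M$ for $f\in\mathscr I$. For $\phi\in\mathscr I$ we have $\sup|U^\varepsilon_\tau\phi-\phi|\le\tau\sup|\mathcal L\phi|$. By density,
$$\lim_{\tau\to0}\sup_\varepsilon\sup_M|U_\tau^\varepsilon\phi-\phi|=0,\qquad\phi\in C(\Gamma).\tag{6.4}$$
Put $g=U_tf\in C(\Gamma)$, and write
$$U_t^\varepsilon f-g=U_t^\varepsilon(f-U_\tau^\varepsilon f)+U_\tau^\varepsilon(U_t^\varepsilon f-g)+(U^\varepsilon_\tau g-g).$$
By (6.4), the first and last terms are uniformly small when $\tau$ is small. Fix such a $\tau$. For $\phi\in\mathscr I$, (5.1) and (3.6) bound the middle term by
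$$\sup|\phi-g|+C_\tau\|U_t^\varepsilon f-\phi\|_{L^4}+O(h).$$
By (6.3) and boundedness, $U_t^\varepsilon f\to g$ in $L^4$. Letting $\varepsilon\to0$ and then $\phi\to g$ uniformly shows that the middle term tends to zero. $\square$

*Proof of Theorem 2.5.* Let $\mathscr I$ be the algebra of all smooth first integrals. They are constant on the connected components of level sets of $H$, and by Remark 2.7 they separate these components. Thus $\Gamma$ is the Reeb graph and $\mathcal H=L^2(\Gamma,\pi_*\lambda)$. On the edge $I_k$, put
$$\mathsf a_k=A_kT_k,\qquad\mathsf b_k=\oint_{\gamma_k(z)}\frac{\beta\cdot\nabla H}{|\nabla H|}\,dl.$$
The divergence theorem gives $\frac12\mathsf a_k'+\mathsf b_k=T_kB_k$.

Both $dH$ and the measure $dl/|\nabla H|$ are invariant under the flow. Hence replacing $a$ by $\Sigma/t_*$ does not change $\mathsf a_k$, and by (H3), $\mathsf a_k$ is comparable to $\oint|\nabla H|\,dl$. It follows that $\mathsf a_k$ has a positive limit at an interior vertex. Near an exterior vertex $z_0$ it is comparable to $|z-z_0|$, while $\mathsf b_k=O(|z-z_0|)$ by the divergence theorem. Thus $\mathsf b_k/\mathsf a_k$ is bounded. The period $T_k$ is integrable, and it is bounded near exterior vertices.

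Over $I_k$, each $u\in\mathcal V$ has the form $u_k(H)$, with $\int\mathsf a_k|u_k'|^2dz<\infty$. It therefore has a limit at each interior vertex. These limits agree for the edges meeting at the vertex, because the traces of $u$ from the two sides of each separatrix arc agree. Conversely, Lipschitz functions on $\Gamma$ belong to $\mathcal V$. By the coarea formula,
$$\mathcal E(u,v)=\sum_k\int_{I_k}\big(\tfrac12\mathsf a_ku_k'v_k'-\mathsf b_ku_k'v_k\big)dz,\qquad\langle u,v\rangle=\sum_k\int_{I_k}u_kv_kT_k\,dz.$$

Let $f\in C(\Gamma)$ and $u=R_\alpha f$. By (6.2), $|u|\le\sup|f|/\alpha$. Inside $I_k$, the function $y=\mathsf a_ku_k'$ solves
$$\tfrac12y'+(\mathsf b_k/\mathsf a_k)\,y=T_k(\alpha u-f),\tag{6.5}$$
which is the equation $\frac12A_ku''+B_ku'=\alpha u-f$. Hence $y$ has finite limits at both ends of the edge. At an exterior vertex the limit is zero, since otherwise $u$ would grow logarithmically. Then (6.5) gives $y=O(|z-z_0|)$, so $u'$ is bounded. Thus $u\in C(\Gamma)$. Integration by parts in the identity $\mathcal E_\alpha(u,v)=\langle f,v\rangle$, with $v$ Lipschitz, gives (2.3). So $u$ lies in the domain described in the theorem.

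Conversely, let $u$ lie in that domain, and define $f$ by (6.5). The same argument shows that $u$ is Lipschitz on $\Gamma$. Integration by parts gives $\mathcal E_\alpha(u,v)=\langle f,v\rangle$ for bounded $v\in\mathcal V$, and hence for all $v\in\mathcal V$ by truncation. Thus $u=R_\alpha f$.

We have shown that the Markovian resolvent $R_\alpha$ acts on $C(\Gamma)$, with the stated range. By (6.3) and (6.4), $\alpha R_\alpha f\to f$ uniformly as $\alpha\to\infty$. By the Hille–Yosida theorem, $U_t$ is a Feller semigroup on $C(\Gamma)$ with the stated generator. Theorem 2.4(iii) completes the proof. $\square$

## Appendix A. Tightness

**Lemma A.1.** *The laws of $\pi(X_{t/\varepsilon})$ in $C([0,\infty),\Gamma)$ are tight, for arbitrary initial points.*

*Proof.* A countable dense subset of $\mathscr I$ embeds $\Gamma$ in $\mathbb R^{\mathbb N}$, so it suffices to consider one $f\in\mathscr I$. Put $\Delta_r=f(X_r)-f(X_s)$ and $\tau=\varepsilon(t-s)$. By Kolmogorov's criterion, it is enough to prove that
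$$\mathbf E\Delta_t^4\le C\tau^{3/2}\quad\text{for }\tau\le1.$$

If $\tau\le\varepsilon^2$, then $|\Delta_t|\le C\tau/\varepsilon\le C\sqrt\tau$.

Suppose that $\tau\ge\varepsilon^{1/4}$. The corresponding moment for $Y$ is at most $C\tau^2$, because $\bar Bf=0$. Expand the fourth power and apply Theorem 2.2 with $\delta=1/8$. The error is at most $C\varepsilon^{3/8}\le C\tau^{3/2}$.

Finally, let $\varepsilon^2\le\tau\le\varepsilon^{1/4}$. Apply Lemma 3.3 with $\mathsf P=\tilde B$ to $w=(f-f(X_s))^4$. This is permitted by linearity, the powers of $f(X_s)$ being multiples of weights. Along the trajectory,
$$\mathcal Tw=0,\qquad|B\chi w|\le\Lambda\Delta_r^2,\qquad|\mathcal B(w)|\le\Lambda(|\Delta_t|^3+\varepsilon^3).$$
The same estimates hold with any $r\in[s,t]$ in place of $t$. Hence $m=\sup_{s\le r\le t}\mathbf E\Delta_r^4$ satisfies
$$m\le\Lambda\big(\tau m^{1/2}+\varepsilon m^{3/4}+\varepsilon^4\big).$$
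It follows that $m\le\Lambda(\tau^2+\varepsilon^4)\le\Lambda\tau^2\le C\tau^{3/2}$. $\square$
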